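# Dispersion for the Fibonacci Hamiltonian at every coupling and phase, and Fourier decay without area preservation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a polynomial $\ell^1\to\ell^\infty$ dispersive estimate for the Fibonacci Hamiltonian, for every coupling constant and uniformly in the phase. We also remove area preservation from Leclerc's theorem on Fourier decay of equilibrium states of surface diffeomorphisms. Both results follow from a Fourier decay theorem for non-stationary complex measures whose cylinder masses are matrix products.

## 1. Introduction

Let $\alpha_0=(\sqrt5-1)/2$, $V>0$ and $\omega\in\mathbb R/\mathbb Z$. The Fibonacci Hamiltonian acts on $\ell^2(\mathbb Z)$ by
$$(H_{V,\omega}\psi)(n)=\psi(n+1)+\psi(n-1)+V1_{[1-\alpha_0,1)}(n\alpha_0+\omega \bmod 1)\,\psi(n).$$
Its spectrum $\Sigma$ is a Cantor set independent of $\omega$, and is purely singular continuous [S2, DL].

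### Previous results

Leclerc [L1] proved polynomial Fourier decay for equilibrium states of *area-preserving* Axiom A surface diffeomorphisms whose stable or unstable line field is not $C^2$. Earlier he had treated dissipative attractors in the unstable direction [L3]. In [L1] he deduced that, for *small* $V$,
$$\Big|\int\langle\delta_0,e^{-itH_{V,\omega}}\delta_0\rangle\,d\omega\Big|\le C|t|^{-\rho}.$$
He conjectured the same bound for $\|\int e^{-itH_{V,\omega}}\delta_0\,d\omega\|_\infty$, and described the individual spectral measures as seemingly out of reach. In [L2] he showed that the other phase-averaged matrix elements tend to zero, for small $V$ and without a rate.

The recent paper [BDFY] records two classes of aperiodic almost periodic operators with a dispersive estimate: that of [BZ], and its own limit-periodic class. Both have purely absolutely continuous spectrum.

### New results

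**Theorem A.** *For every $V>0$ there are $\rho,C>0$ such that, for all $\omega$ and $t$,*
$$\|e^{-itH_{V,\omega}}\|_{\ell^1\to\ell^\infty}\le C(1+|t|)^{-\rho}.$$
*The same holds for $\chi(H_{V,\omega})e^{-it\varphi(H_{V,\omega})}$ whenever $\chi\in C^\alpha$, $\varphi\in C^{1+\alpha}$ is real and $\varphi'\neq0$, with $\rho=\rho(V,\alpha)$ and $C=C(V,\alpha,\chi,\varphi)$.*

This removes the smallness of $V$, the phase average, and the restriction to one matrix element. In particular it proves Leclerc's conjecture. Our exponent $\rho$ is not explicit.

**Corollary.** *If $d>1/(2\rho)$, the separable operator $\sum_{j=1}^d 1\otimes\cdots\otimes H_{V,\omega_j}\otimes\cdots\otimes1$ on $\ell^2(\mathbb Z^d)$ has purely absolutely continuous spectrum for all phases.*

Indeed, the spectral measure of each lattice site has Fourier transform $O((1+|t|)^{-d\rho})$, which lies in $L^2$.

Now let $f$ be a $C^\infty$ surface diffeomorphism and $\Lambda$ an infinite basic set, that is, a compact, locally maximal, transitive hyperbolic set. A derivative *along* a set without isolated points is a limit of difference quotients taken within that set. Call $E^s$ **rough** if it is not infinitely differentiable along $\gamma\cap\Lambda$ for some local unstable manifold $\gamma$. Define roughness of $E^u$ symmetrically.

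**Theorem B.** *Let $\mu$ be the equilibrium state of a Hölder potential on $\Lambda$, and let $0<\alpha<1$. There is $\rho>0$ with the following properties.*

*(a) If $E^s$ is rough, then $\int e^{it\psi}\chi\,d\mu=O(|t|^{-\rho})$ for all $\chi\in C^\alpha$ and real $\psi\in C^{1+\alpha}$ with $d\psi|_{E^u}\ne0$ on $\Lambda\cap\operatorname{supp}\chi$.*

*(b) Suppose that $E^s$ and $E^u$ are both rough, or that one of them is rough and $|\det Df|=1$ on $\Lambda$. Then $\int e^{i\xi\cdot\varphi}\chi\,d\mu=O(|\xi|^{-\rho})$ for every $C^{1+\alpha}$ chart $\varphi$ and every $\chi\in C^\alpha$ compactly supported in its domain. That is, $\mu$ has positive lower Fourier dimension.*

**Remark.** Theorem B contains [L1, Theorem 1.4] when "not $C^2$" is read with derivatives along $\Lambda$. Some such reading is necessary, because having no $C^2$ extension is not enough.

To see this, take the horseshoe with branches $(3x,y/3)$ and $(3-3x,1-y/3+\epsilon x)$, with $\epsilon>0$ small. On a vertical leaf, the slopes of $E^u$ at heights $y,y'$ differ by $\asymp|y-y'|^2$. The first two derivatives of a $C^2$ extension would vanish on this perfect set, contradicting Taylor's formula. Yet the measure of maximal entropy projects to the Cantor–Lebesgue measure, which has no Fourier decay. Our proofs use no result of [L1].

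**Sources of ideas.** Section 3 develops the templates of Tsujii–Zhang [TZ] and Leclerc's non-concentration modulo polynomials [L1]. Section 4 adapts the block decomposition of Bourgain–Dyatlov [BD]. Section 5 evaluates Anosov's obstruction [An] exactly, on the periodic orbit used in [L1]. The main new step is Section 6, which shows that the spectral measures are matrix products. Its use of norms of solutions is in the spirit of [JL].

Throughout, $C,c>0$ and $\theta\in(0,1)$ are constants that may change from line to line.

## 2. Coordinates on a basic set

In Sections 2–4, $f|_\Lambda$ is mixing. We use Markov partitions, bounded distortion, and the following classical facts [Bo, HP, PT].

- Local stable and unstable manifolds depend continuously on the point in the $C^\infty$ topology.
- On a surface they are tangent to $C^{1+\alpha'}$ line fields defined near $\Lambda$, for some $\alpha'>0$. Hence holonomies are $C^{1+\alpha'}$.

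Fix an adapted metric, a small interval $I$ centred at $0$, and a Markov partition of diameter much smaller than $|I|$. Let $X$ be the space of futures $x=x_0x_1\ldots$, with shift $\sigma$, and let $X^-$ be the space of pasts $y=\ldots y_{-1}y_0$. All words are admissible. The cylinder $[x_0\ldots x_j]$ has *depth* $j$. When we say that two futures agree on an interval of indices, negative indices are ignored.

For $x_0=y_0$, let $\pi(y,x)\in\Lambda$ be the coded point. For each letter $a$, fix a future $x^a$ starting with $a$ and a past $y^a$ ending with $a$.

Let $\gamma_y$ be the local unstable manifold of $p_y=\pi(y,x^{y_0})$. Let $J^u,J^n$ be the norms of $Df$ on the tangent line of an unstable leaf and on the quotient by that line. On $\gamma_y$ put
$$h^\bullet(q)=\prod_{j\ge1}J^\bullet(f^{-j}q)/J^\bullet(f^{-j}p_y),\qquad\bullet\in\{u,n\}.$$
Parametrize $\gamma_y$ with speed $h^u$, starting from $\gamma_y(0)=p_y$. Set $\iota_y(z,s)=\exp_{\gamma_y(z)}(sh^n\mathbf n)$, where $\mathbf n$ is the unit normal. These charts are $C^\infty$-continuous in $y$. By construction,
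$$\iota_{ya}^{-1}f\iota_y(z,s)=\big(\lambda z+z_*+sB_1(z,s),\ \kappa s\,e^{sB_2(z,s)}\big).\tag{2.1}$$
Here $\lambda,\kappa,z_*$ are numbers depending on $ya$, $|\lambda|\ge1+c$, and $B_1,B_2$ are uniformly smooth. The inverse $\mathcal A_{ya}$ of $z\mapsto\lambda z+z_*$ maps $I$ into $I$.

Define $z_y:[y_0]\to I$ by $\pi(y,x)=\gamma_y(z_y(x))$. If $y_0=y_0'$, write $dz_{y'}/dz_y$ for the derivative of the stable holonomy, viewed as a function on $[y_0]$.

Put $z(x)=z_{y^{x_0}}(x)$. Then $z(x)=g_{x_0x_1}(z(\sigma x))$, where each $g_{ab}$ is a $C^{1+\alpha'}$ contraction: a holonomy followed by an affine map. Let
$$G_j(x)=(g_{x_0x_1}\circ\cdots\circ g_{x_{j-1}x_j})'(z(\sigma^jx)).$$
Since $f$ is affine on leaves,
$$G_j(x)=\mathrm{const}(x_0\ldots x_j)\,\frac{dz_{y}}{dz_{y^{x_j}}}(\sigma^jx),\qquad y=y^{x_0}x_1\ldots x_j.\tag{2.2}$$
Bounded distortion gives $r(x_0\ldots x_j):=\operatorname{diam}z([x_0\ldots x_j])\asymp|G_j(x)|$. If $x,x'$ agree on $[0,j+L]$, it also gives
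$$\begin{aligned}G_j(x')&=G_j(x)(1+O(\theta^L)),\\ z(x)-z(x')&=G_j(x)\big(z(\sigma^jx)-z(\sigma^jx')\big)(1+O(\theta^L)).\end{aligned}\tag{2.3}$$

We will use the usual Moran covering property.

**(Cov)** The set of $x$ with $z(x)$ in a given interval of length $\delta<1$ is covered by $C$ cylinders of depth $\lfloor c\log(1/\delta)\rfloor$. So is the set of $y$ with $p_y$ in a given ball of radius $\delta$.

This holds because the images of disjoint cylinders of size $\asymp\delta$ contain disjoint relative balls of radius $c\delta$.

Call a positive measure $\nu$ on $X$ **regular** if $\nu(X)\le C$ and $\nu[wa]\ge c\,\nu[w]$ for all nonempty words $w$ and all admissible next letters $a$. By mixing, every word has at least two continuations of some fixed length. Hence
$$\nu[ww']\le C\theta^{|w'|}\nu[w].\tag{2.4}$$
All estimates below depend on a regular measure only through its two constants.

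## 3. Non-concentration

Assume that $E^s$ is rough. In the chart $\iota_y$, let the stable line field be spanned by $(\vartheta_y(z,s),1)$, and put $\Theta_y(z)=\partial_z\vartheta_y(z,0)$.

**Lemma 3.1.** *There are uniformly smooth functions $U_y$ and a constant $C_1>0$ such that $Z_y=\Theta_y-U_y$ has the following property. Let $N\in\mathbb N$, let $\nu$ be regular, and let $n$ be large in terms of $N$ and $\nu$. For every $y$, every polynomial $P$ of degree at most $N$, and every cylinder $[w]\subset[y_0]$ of depth $n$, the set*
$$\{x\in[w]:|Z_y-P|(z_y(x))\le e^{-C_1n}\}$$
*is covered by cylinders of depth $2n$ with total mass at most $e^{-c(N,\nu)n}\nu[w]$.*

It is important that $C_1$ does not depend on $N$.

*Proof.* Let $K_y=z_y([y_0])$ and $\hat K_y=\{z\in\operatorname{int}I:\gamma_y(z)\in\Lambda\}$. These sets have no isolated points. By (2.1), on $\Lambda$ we have
$$\kappa\,\vartheta_{ya}(\lambda z+z_*,0)=\lambda\vartheta_y(z,0)+B_1(z,0).$$
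Differentiating gives $\Theta_{ya}=\kappa^{-1}\Theta_y\circ\mathcal A_{ya}+S_{ya}$ on $\hat K_{ya}$, with $S_{ya}$ uniformly smooth.

Choose $N_0$ so that $|\kappa\lambda^{N_0}|\ge2$ always. The equation
$$U_{ya}^{(N_0)}=\kappa^{-1}\lambda^{-N_0}U_y^{(N_0)}\circ\mathcal A_{ya}+S_{ya}^{(N_0)}$$
is a contracting fixed point problem in $C(X^-,C^r(I))$ for every $r$. Integrating its solution $N_0$ times from $0$ defines $U_y$. Then
$$Z_y\circ\mathcal A_{ya}=\kappa Z_{ya}+(\text{a polynomial of degree}<N_0)\quad\text{on }\hat K_{ya}.\tag{3.1}$$

We may assume $N\ge N_0$. We claim that no $Z_y|_{K_y}$ is a polynomial of degree at most $N$. Suppose one is. The set $K_y$ has nonempty interior in $\hat K_y$. By (3.1), $Z_{yw}$ is then such a polynomial on all of $\hat K_{yw}$, for every $w$ with a suitable prefix. These pasts $yw$ are dense in $X^-$. By continuity and local product structure, every $Z_{y'}$ is polynomial on $\hat K_{y'}$. So every $\Theta_{y'}$ agrees on $\hat K_{y'}$ with a smooth function, contradicting roughness.

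Fix a norm on polynomials of degree at most $N$. Since each $K_y$ is infinite, the claim and compactness of $X^-$ give
$$\sup_{K_y}|Z_y-P|\ge2c_N(1+\|P\|)\qquad\text{for all }y,P.$$
The functions $(Z_y-P)/(1+\|P\|)$ are equicontinuous. Hence $|Z_y-P|\ge c_N$ on the image of some cylinder of a fixed depth $l_N$.

Let $\kappa_0=\min(1,\inf|\kappa|)$. By (3.1), every cylinder of depth $j$ contains one of depth $j+l_N$ on whose image $|Z_y-P|\ge c_N\kappa_0^j$. Remove such cylinders successively, $\lfloor n/l_N\rfloor$ times, between depths $n$ and $2n$. Each step removes a fixed fraction of the remaining mass. Any $C_1$ with $e^{-C_1}<\kappa_0^2$ works. ∎

**Proposition 3.2.** *There is $C_4$ with the following property. Let $\nu$ be regular, $y_0=y_0'$, $\operatorname{dist}(p_y,p_{y'})\ge e^{-n}$ and $\tau\in\mathbb R$. Then the set*
$$\Big\{x\in[y_0]:\Big|\log\Big|\frac{dz_{y'}}{dz_y}(x)\Big|-\tau\Big|\le e^{-C_4n}\Big\}$$
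*is covered by cylinders of depth at most $C_4n$ with total mass at most $Ce^{-cn}$.*

*Proof.* Append the same word $w$ of length $m$ to $y$ and to $y'$. After $j$ letters, the second leaf is a graph $s=s_j(z)$ over $I$ in the chart of the first. Let $\chi_j(z)$ be its own parameter at the point $(z,s_j(z))$.

These functions are uniformly smooth and $\|s_j\|_{C^0}\le C\theta^j$, so interpolation gives $\|s_j\|_{C^2}\le C\theta^j$. The unstable field is Lipschitz, so $|s_0'|\le C|s_0|$ and $|s_0|\ge ce^{-n}$.

Put $F_j(z)=\lambda z+z_*+s_jB_1(z,s_j)$. Then $F_j(I)\supset I$, $|F_j'|\ge1+c$, and
$$s_{j+1}\circ F_j=\kappa s_je^{s_jB_2(z,s_j)},\qquad\chi_{j+1}\circ F_j=(\text{affine})\circ\chi_j.$$
Thus $e_j=\sup_I(|s_j'/s_j|+|\chi_j''/\chi_j'|)$ satisfies $e_{j+1}\le\theta e_j+C\|s_j\|_{C^2}$, and so $e_m\le C\theta^m$. With $d=s_m(0)$ we obtain
$$s_m=d(1+O(\theta^m)),\qquad s_m'=O(|d|\theta^m),\qquad ce^{-n-Cm}\le|d|\le C\theta^m.$$

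Let $\Xi$ solve $\partial_s\Xi=\vartheta_{yw}(\Xi,s)$ with $\Xi(z,0)=z$. The holonomy is $z\mapsto\chi_m(\hat z)$, where $\hat z=\Xi(z,s_m(\hat z))=z+O(|d|)$. Its derivative is
$$\frac{\chi_m'(\hat z)\,\partial_z\Xi}{1-\vartheta_{yw}s_m'(\hat z)},\qquad\text{and}\qquad\log\partial_z\Xi(z,s)=s\Theta_{yw}(z)+O(|s|^{1+\alpha'}).$$
Therefore, at $z=z_{yw}(x)$,
$$\log\Big|\frac{dz_{y'w}}{dz_{yw}}(x)\Big|=W(z)+d\,Z_{yw}(z)+O(|d|\theta^m),\tag{3.2}$$
where $W=\log|\chi_m'|+dU_{yw}$ is uniformly smooth. Since $f$ is affine on leaves, the left side differs by a constant from $\log|dz_{y'}/dz_y|$ at the corresponding point of $[y_0w]$.

Choose $m=C_2n$ so that the error in (3.2) is $O(|d|e^{-2C_1n})$. Then $|d|\ge e^{-C_3n}$. Next choose $N$ so large that, on the image of each cylinder of depth $n$, $W$ is within $O(e^{-(C_3+2C_1)n})$ of a Taylor polynomial of degree $N$. Finally take $C_4\ge\max(C_3+2C_1,C_2+2)$.

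On each such cylinder, the inequality in the statement implies $|Z_{yw}-P|\le Ce^{-2C_1n}$ for a single polynomial $P$. Apply Lemma 3.1 to $\sigma^m_*(\nu|_{[y_0w]})$, and sum over the cylinders and over $w$. ∎

**Lemma 3.3.** *Let $\nu',\nu''$ be regular, $x^*\in X$ and $L\ge1$. Give each $x$ that agrees with $x^*$ outside $(L,3L)$ the weight*
$$p(x)=\nu'[x_L\ldots x_{2L}]\,\nu''[x_{2L}\ldots x_{3L}].$$
*There are $\gamma,c_0>0$, independent of $x^*$ and $L$, such that for all $\tau\in\mathbb R$ and $\delta\ge e^{-c_0L}$,*
$$p\{x:|\log|G_{4L}(x)|-\tau|\le\delta\}\le C\delta^\gamma.$$

*Proof.* We may assume $\delta$ is small. Fix the letter $x_{2L}$. Then $p$ is a product measure in $w=x_0\ldots x_{2L}$ and $u=\sigma^{2L}x$. By Cauchy–Schwarz, the square of the mass in question is at most $C$ times the mass of the triples $(w,w',u)$ for which both $(w,u)$ and $(w',u)$ lie in the set.

Let $y,y'$ be the pasts attached to $w,w'$ in (2.2). Since $G_{4L}(x)=G_{2L}(x)G_{2L}(u)$, such a triple satisfies
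$$\big|\log|dz_{y'}/dz_y|(u)-\tau(w,w')\big|\le2\delta$$
for a number $\tau(w,w')$. Put $n=\lfloor C_4^{-1}\log(1/(2\delta))\rfloor$. The pairs with $\operatorname{dist}(p_y,p_{y'})<e^{-n}$ have mass $O(e^{-cn})$, by (Cov) and (2.4). For each other pair, Proposition 3.2 bounds the mass of the possible $u$ by $Ce^{-cn}$. For small $c_0$, all cylinders used have depth at most $L$, so these bounds apply to the discrete weights. ∎

## 4. Fourier decay for matrix product measures

Let $\mu$ be a complex measure on a cylinder $X_0\subset X$. Suppose that for $x\in X_0$ and $j\ge0$ we are given row vectors $v(x)$, square matrices $A_j(x)$ and column vectors $N_j(x)$, all of a fixed size. Suppose also that $\nu_j$ are uniformly regular measures on $X$. Write $A_{i,j}=A_i\cdots A_{j-1}$.

We call $\mu$ a **matrix product measure** if such data exist and satisfy the following.

**(M1)** $\mu[x_0\ldots x_j]=v(x)A_{0,j}(x)N_j(x)$ whenever $j$ is at least the depth of $X_0$.

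**(M2)** $|v|,|N_j|\le C$ and $\|A_{i,j}(x)\|\le C\nu_i[x_i\ldots x_j]$.

**(M3)** The following bounds hold:

- $|v(x)-v(x')|\le C\theta^L$ if $x,x'$ agree on $[0,L]$;
- $|N_j(x)-N_j(x')|\le C\theta^L$ if they agree on $[j-L,j+L]$ and $L\le j$;
- $\|A_{i,j}(x)-A_{i,j}(x')\|\le C\theta^L\nu_i[x_i\ldots x_j]$ if they agree on $[i-L,j+L]$.

**Theorem 4.1.** *Suppose $E^s$ is rough and $\mu$ is a matrix product measure. Let $\chi$ be Hölder on $X_0$. Let $\phi$ be real and $C^{1+\alpha}$, with $|\phi'|\ge c$, on the interval spanned by $z(X_0)$. Then*
$$\Big|\int e^{it\phi(z(x))}\chi(x)\,d\mu(x)\Big|\le C|t|^{-\rho}.$$
*The constants depend on $\mu,\chi,\phi$ only through the stated bounds and norms. The exponent $\rho>0$ depends on $\chi,\phi$ only through their Hölder exponents.*

We use the following consequence of Bourgain's sum-product theorem [BD, Proposition 3.2].

**(SP)** For each $\gamma>0$ there are $k\in\mathbb N$ and $\epsilon_1>0$ with the following property. Let $|\xi|\ge1$. Let $m_1,\dots,m_k$ be measures on $[1,2]$ giving mass at most $C_0\delta^\gamma$ to every interval of length $\delta\ge|\xi|^{-1}$. Then
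$$\Big|\int e^{i\xi\zeta_1\cdots\zeta_k}\,dm_1(\zeta_1)\cdots dm_k(\zeta_k)\Big|\le C(C_0,\gamma)|\xi|^{-\epsilon_1}.$$

*Proof of Theorem 4.1.* Absorb $\chi$ into $v$. Take $\gamma$ from Lemma 3.3 and $k$ from (SP). For large $|t|$ put $L=\lfloor\epsilon\log|t|\rfloor$ and $\eta=e^{\epsilon L}$, where $\epsilon$ is a small constant.

Let $\Omega_D=\{x\in X_0:\sigma^Dx=x^{x_D}\}$. This set contains one point of each cylinder of depth $D$ in $X_0$. The integral is the limit, as $D\to\infty$, of
$$\sum_{x\in\Omega_D}e^{it\phi(z(x))}v(x)A_{0,D}(x)N_D(x).$$
We bound this sum uniformly for large $D$.

*Step 1: separating the variables.* Put $i_l=4lL$ for $0\le l\le k$. Describe $x$ by three pieces of data:

- $\mathbf a$, its letters within distance $L$ of some $i_l$;
- $b_l$, its letters in $(i_{l-1}+L,i_l-L)$, for $1\le l\le k$;
- its tail $u=\sigma^{i_k}x$.

For fixed $\mathbf a$, the variables $b_1,\dots,b_k,u$ range over a product set. Fix a point $x^*$ of that set. Let $x^{(l)}$ be $x^*$ with its $l$-th block replaced by $b_l$, and let $x^{(k+1)}$ be $x^*$ with its tail replaced by $u$. Replace the weight of $x$ by
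$$v(x^*)\,A_{i_0,i_1}(x^{(1)})\cdots A_{i_{k-1},i_k}(x^{(k)})\,(A_{i_k,D}N_D)(x^{(k+1)}).$$
By (M2) and (M3), the error is at most $C\theta^L$ times a product of $k+1$ cylinder masses. These products have bounded sum over $\Omega_D$, so the total error is $O(\theta^L)$.

Cut $A_{i_{l-1},i_l}$ into four factors of length $L$. By (M2), its norm at $x^{(l)}$ is at most $Ca_lp_l(b_l)$. Here $a_l$ is the product of the two outer cylinder masses and depends only on $\mathbf a$. The product $p_l$ of the two inner masses is a weight as in Lemma 3.3.

Put $p(u)=\nu_{i_k}[x_{i_k}\ldots x_D]$. Then $\sum_{\mathbf a}a_1\cdots a_k\sum_up(u)\le C$. Expanding the matrix product into entries, it suffices to prove, for fixed $\mathbf a$ and all scalar functions $|\beta_l|\le p_l$ and $|\beta|\le p$, that
$$\Big|\sum_{\mathbf b,u}e^{it\phi(z(x))}\beta_1(b_1)\cdots\beta_k(b_k)\beta(u)\Big|\le Ce^{-cL}\sum_up(u).\tag{4.1}$$

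*Step 2: linearizing the phase.* Let $\zeta_l(b_l)=G_{4L}(\sigma^{i_{l-1}}x^{(l)})$. Split the sum into $O(L^k)$ parts, on each of which $\zeta_l/s_l\in[1,2)$ for fixed signed powers of two $s_l$. Fix one part, and put $t_*=t\phi'(z(x^*))s_1\cdots s_k$.

For small $\epsilon$ we have $|t_*|\ge|t|^{1/2}$. We can then partition the cylinder of possible tails into cylinders $[w]$ with $r(w)\asymp\eta/|t_*|$. If $x,x'$ have the same $\mathbf a,\mathbf b$ and have tails $u,u'\in[w]$, then (2.3) gives
$$t\phi(z(x))-t\phi(z(x'))=\xi(u,u')\prod_l\frac{\zeta_l(b_l)}{s_l}+O(\eta\theta^L),$$
where $\xi(u,u')=t_*(z(u)-z(u'))=O(\eta)$.

*Step 3: cancellation.* By Cauchy–Schwarz in $\mathbf b$, the squared modulus of the contribution of $[w]$ is at most
$$C\sum_{u,u'\in[w]}p(u)p(u')\Big(\Big|\sum_{\mathbf b}e^{i\xi(u,u')\prod_l\zeta_l/s_l}\prod_lp_l(b_l)\Big|+\eta\theta^L\Big).$$
The pairs with $|\xi|\le\eta^{1/2}$ have mass at most $C\eta^{-c}\nu_{i_k}[w]^2$, by bounded distortion, (Cov) and (2.4). For the other pairs, Lemma 3.3 and (SP) bound the inner sum by $C\eta^{-\epsilon_1/2}$, provided $\epsilon<c_0$.

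For small $\epsilon$, the contribution of $[w]$ is therefore $O(e^{-cL}\nu_{i_k}[w])$. Summing over $w$ and over the $O(L^k)$ parts proves (4.1). ∎

### Proof of Theorem B

Pass to an iterate and a mixing component. This preserves roughness and the class of equilibrium states.

The marginal $\nu$ of $\mu$ on $X$ is a Gibbs measure: $d\nu(ax)=e^{g(ax)}d\nu(x)$ for a Hölder function $g$ [Bo]. It is regular. On any cylinder it is a matrix product measure, with
$$v=1,\qquad A_j=e^{g\circ\sigma^j},\qquad\nu_j=\nu,\qquad N_j(x)=\nu[x_0\ldots x_j]/A_{0,j}(x).$$
Condition (M3) follows from Hölder continuity of $g$ and the formula
$$N_j(x)=\int_{[x_j]}\frac{A_{0,j}(x_0\ldots x_{j-1}u)}{A_{0,j}(x)}\,d\nu(u).$$

Given the past $y$, the conditional law of the future has a uniformly Hölder density with respect to $\nu|_{[y_0]}$. Also, $\psi(\pi(y,x))$ is a uniformly $C^{1+\min(\alpha,\alpha')}$ function of $z(x)$. Split $X$ into cylinders of a large fixed depth and discard those on which $\chi(\pi(y,\cdot))$ vanishes. Applying Theorem 4.1 and integrating in $y$ proves (a).

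For (b), take a fine partition of unity. On each piece, the function $\xi\cdot\varphi/|\xi|$ has derivative bounded below along $E^u$ or along $E^s$, uniformly in $\xi$. So it suffices to have the conclusion of (a) for both $f$ and $f^{-1}$. This is immediate if both fields are rough.

Suppose instead that $E^s$ is rough and $|\det Df|=1$ on $\Lambda$. Roughness was used only through Lemma 3.3 with $\nu'=\nu''=\nu$, so it suffices to transfer that lemma to $f^{-1}$. Its weights are comparable to $\nu[x_L\ldots x_{3L}]$, and so are the weights of the reversed words for $f^{-1}$.

Let $q$ vary over points whose two-sided codes are fixed outside $(L,3L)$. Then $q$ and $f^{4L}q$ vary by $O(\theta^L)$. Up to additive constants and errors $O(\theta^L)$, we thus have
$$\log|G_{4L}|=-\log\|Df^{4L}|_{E^u(q)}\|=\log\|Df^{4L}|_{E^s(q)}\|.$$
In the same sense, the last expression is $\log|G_{4L}|$ for $f^{-1}$ and the reversed word. So Lemma 3.3 holds for $f^{-1}$ with a smaller $c_0$. The case of rough $E^u$ is symmetric. ∎

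## 5. The trace map is rough for every coupling

Let $T(t_1,t_2,t_3)=(t_1t_2-t_3,t_1,t_2)$ and $\ell(E)=(E-V,E,2)$. The map $T$ preserves the smooth surface
$$S_V=\{t_1^2+t_2^2+t_3^2-t_1t_2t_3=4+V^2\}\supset\ell(\mathbb R)$$
and a smooth area on it. The following facts are known for every $V>0$.

**(T1)** [S1] An energy $E$ lies in $\Sigma$ if and only if $\ell(E)$ has bounded forward orbit. These orbits are uniformly bounded, and $\min(|t_1|,|t_2|)\le2$ along them.

**(T2)** [Cs, DG, Ca] The set $\Lambda_V\subset S_V$ of points with bounded full orbit is a basic set and a Cantor set.

**(T3)** [DGY, Theorem 1.5] The line $\ell$ is transverse to the stable manifolds of $\Lambda_V$.

**Lemma 5.1 (Anosov's obstruction).** *Suppose that, near a fixed point in $\Lambda$, there are smooth coordinates in which*
$$f(\xi,\eta)=\big(\lambda\xi(1+\beta\xi\eta),\ \lambda^{-1}\eta(1+\beta'\xi\eta)\big)+O(4),\qquad\lambda>1.\tag{5.1}$$
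*If $\beta\ne0$, then $E^s$ is rough.*

*Proof.* Straighten the unstable manifold to $\{\eta=0\}$. This does not change the 3-jet. Write $E^s=\mathbb R(\vartheta(\xi),1)$ on it. Invariance gives
$$(\lambda^{-1}+O(\xi^3))\,\vartheta(\lambda\xi+O(\xi^4))=(\lambda+O(\xi^3))\vartheta(\xi)+\lambda\beta\xi^2+O(\xi^3),$$
where all error terms are smooth. If $\vartheta$ were twice differentiable along $\Lambda$, we would get $\lambda\vartheta''(0)=\lambda\vartheta''(0)+2\lambda\beta$. ∎

**Proposition 5.2.** *For every $V>0$, $E^s$ is rough on $\Lambda_V$.*

*Proof.* We use a version of the shear coordinates on the one-holed torus. Let $m>1$ satisfy $m-1/m=V$. With $d=y-1/y$, set
$$\Pi_m(x,y)=(t_1,t_2,t_3)=\Big(\frac{xyd}m-\frac mx,\ \ xd+\frac1{xy},\ \ \frac ym+\frac my-\frac m{x^2y}\Big).$$
Direct expansion gives
$$t_0:=t_1t_2-t_3=\frac{x^2yd^2}m-my-\frac1{my},\qquad t_1^2+t_2^2-t_0t_3=(m+1/m)^2,$$
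$$T\Pi_m(x,y)=\Pi_{1/m}(y,xd/m),\qquad xy\,\frac{\partial(t_2,t_1)}{\partial(x,y)}=t_0-t_3.$$
So $\Pi_m$ maps into $S_V$, and $T^2\Pi_m=\Pi_mF$, where $F(x,y)=(x',y')$ is given by
$$x'=x(y-1/y)/m,\qquad y'=my(x'-1/x').$$
The map $F$ fixes the point with $x,y>1$, $x-1/x=1/m$ and $y-1/y=m$. There $t_0-t_3=mx-y/m>0$, so $\Pi_m$ is a local conjugacy.

In logarithmic coordinates $\mathsf X,\mathsf Y$ centred at this point, $F$ reads
$$\mathsf X'=\mathsf X+\log(\cosh\mathsf Y+b\sinh\mathsf Y),\qquad\mathsf Y'=\mathsf Y+\log(\cosh\mathsf X'+a\sinh\mathsf X'),$$
where $a=\sqrt{1+4m^2}>b=\sqrt{1+4m^{-2}}$. Put $R=ab$. Then $R^2=25+4V^2$ and $a^2+b^2=R^2-15$.

The linear part has determinant $1$ and trace $2+R$. Its eigenvalue $\lambda>1$ therefore satisfies
$$\lambda^{1/2}-\lambda^{-1/2}=\sqrt R,\qquad\varkappa:=\lambda^{1/2}+\lambda^{-1/2}=\sqrt{R+4}.$$
Removing the non-resonant terms of degrees two and three puts $F$ in the form (5.1). It remains to compute $\beta$.

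Work modulo $O(4)$. Let $h$ be the map (5.1) with parameters $\lambda^{1/2},\beta/2,\beta'/2$, so that $h^2=F$. Put
$$u=\mathsf X\circ h/\sqrt b,\qquad v=\mathsf Y/\sqrt a,\qquad\Delta g=(g\circ h-g\circ h^{-1})/\sqrt R.$$
The equations for $F$ become
$$\Delta u=v+b_2v^2+b_3v^3,\qquad\Delta v=u+a_2u^2+a_3u^3.$$
Here $a_2=-\sqrt b\,(a^2-1)/(2a)$ and $a_3=b(a^2-1)/3$, and $b_2,b_3$ are obtained by exchanging $a$ and $b$.

After scaling $\xi$ and $\eta$, the linear parts of $u$ and $v$ are $\xi+\eta$ and $\xi-\eta$. With $\beta^*=\beta\varkappa/(2\sqrt R)$ we have
$$\Delta\xi=\xi+\beta^*\xi^2\eta,\quad\Delta(\xi\eta)=0,\quad\Delta(\xi^2)=\varkappa\xi^2,\quad\Delta(\xi^2\eta)=\xi^2\eta.$$
Let $u_{ij},v_{ij}$ be the coefficients of $\xi^i\eta^j$. Comparing coefficients gives
$$u_{11}=-2a_2,\quad v_{11}=2b_2,\quad\varkappa u_{20}=v_{20}+b_2,\quad\varkappa v_{20}=u_{20}+a_2,$$
$$u_{21}+\beta^*=v_{21}+2b_2(v_{11}-v_{20})-3b_3,\qquad v_{21}+\beta^*=u_{21}+2a_2(u_{11}+u_{20})+3a_3.$$
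Adding the last two equations yields
$$2\beta^*=3(a_3-b_3)-\Big(4-\frac2{R+3}\Big)(a_2^2-b_2^2).$$
Now $3(a_3-b_3)=(a-b)(R+1)$ and $4(a_2^2-b_2^2)=(a-b)(R+3)(R^2-2R+5)/R^2$. Hence
$$\beta^*=\frac{(a-b)V^2}{25+4V^2}\neq0,$$
and Lemma 5.1 applies to $T^2$. ∎

In the coordinates of [L1, §1.4], this formula gives an obstruction of order $V^2$ as $V\to0$, rather than the order $V^{-2}$ stated there. Only its non-vanishing matters.

## 6. Spectral measures are matrix product measures

Fix $V$ and write $H=H_{V,\omega}$. No constant in this section depends on $\omega$ or on a lattice site.

### 6.1. Coding the spectrum

Choose $p\ge6$ such that $\Lambda_V$ is a disjoint union of mixing basic sets of $f=T^p$. The map $T$ permutes them transitively, so $E^s$ is rough on each. Since $\Lambda_V$ is a Cantor set, we can take the Markov rectangles pairwise disjoint.

By (T1), the sets $f^k\ell(\Sigma)$ approach $\Lambda_V$ uniformly. By local maximality, for large $k$ each of their points lies on a local stable manifold, and so has a future $x$. By (T3), the curve $f^k\ell$ crosses all nearby stable leaves transversally. By (T1), these crossings come from $\Sigma$. Thus $E\mapsto x$ is a local homeomorphism whose local inverses are holonomies.

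After subdividing and iterating further, $\Sigma$ splits into finitely many disjoint compact pieces of the following kind. A piece is parametrized by a depth-zero cylinder $X_0$ through $E(x)=\phi(z(x))$, where $\phi\in C^{1+\alpha'}$ and $\phi'\ne0$. For some $k_0\ge1$, the point
$$q_k(x)=f^{k_0+k}\ell(E(x))$$
lies on the local stable manifold coded by $\sigma^kx$.

Fix one piece, and put $\lambda_k(x)=|(f^{k_0+k}\circ\ell)'(E(x))|$. Hyperbolicity and bounded distortion give the following.

**(D1)** $\lambda_{k+1}\asymp\lambda_k$, and $\lambda_i/\lambda_j\le C\theta^{j-i}$ for $i\le j$. If $x,x'$ agree on $[i-L,j+L]$, their values of $\log(\lambda_j/\lambda_i)$ differ by $O(\theta^L)$.

**(D2)** The set $\Sigma_k(x)=E([x_0\ldots x_k])$ has diameter at most $C/\lambda_k$, and distance at least $c/\lambda_k$ from the rest of $\Sigma$.

**(D3)** If $x,x'$ agree on $[i,j]\ni k$, then $|q_k(x)-q_k(x')|\le C(\lambda_i/\lambda_k+\lambda_k/\lambda_j)$. The first term can be omitted if $i=0$.

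In (D3) we used area preservation: the stable contraction from time $i$ to time $k$ is $\asymp\lambda_i/\lambda_k$.

Call a bounded family $F_k(x)$ **local** if $|F_k(x)-F_k(x')|\le C\theta^L$ whenever $x,x'$ agree on $[k-L,k+L]$. For example, $q_k$ is local.

### 6.2. Renormalizing the eigenvalue equation

Let $\varsigma$ be the substitution $\mathsf a\mapsto\mathsf{ab}$, $\mathsf b\mapsto\mathsf a$, where $\mathsf a,\mathsf b$ stand for the potential values $V,0$. For every $\omega$, there are nested partitions of $\mathbb Z$ into *$k$-blocks*, on each of which the potential spells $\varsigma^{p(k_0+k)}(\tau)$ for a *type* $\tau\in\{\mathsf a,\mathsf b\}$ [DL].

Let $M_k^\tau$ be the transfer matrix of such a block at energy $E=E(x)$, acting on vectors $(\psi(n),\psi(n-1))^T$. The trace recursion says that
$$q_k=\big(\operatorname{tr}M_k^{\mathsf a},\ \operatorname{tr}M_k^{\mathsf b},\ \operatorname{tr}M_k^{\mathsf a}(M_k^{\mathsf b})^{-1}\big).$$

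We conjugate these matrices to bounded ones. Let $B^{\mathsf a},B^{\mathsf b}\in SL_2(\mathbb R)$ have traces $q=(t_1,t_2,t_3)\in S_V$ in the above sense. By Fricke's identity, $B^{\mathsf a}B^{\mathsf b}-B^{\mathsf b}B^{\mathsf a}$ has determinant $-V^2$. In particular, the two matrices have no common eigenvector. In a basis where this commutator is $\operatorname{diag}(V,-V)$,
$$B^{\mathsf a}=\begin{pmatrix}t_1/2&a_1\\a_2&t_1/2\end{pmatrix},\qquad B^{\mathsf b}=\begin{pmatrix}t_2/2&b_1\\b_2&t_2/2\end{pmatrix},$$
with $a_1b_2-a_2b_1=V$ and $a_1b_2+a_2b_1=t_1t_2/2-t_3$.

Thus $q$ determines the nonzero rank-one matrix $(a_1,b_1)^T(a_2,b_2)$. Normalize $a_1^2+b_1^2=1$, and require the change of basis to have determinant $\pm1$. The normal form is then determined by $q$ up to a sign. The change of basis is determined by the pair up to signs. Both depend locally analytically on their data.

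The compact set $\Lambda_V\cup\bigcup_{k\ge0}f^k\ell(\Sigma)$ is zero-dimensional, being a countable union of Cantor sets. So the signs can be chosen continuously on it. We obtain Lipschitz normal forms $B^\tau(q)$. We also obtain a Lipschitz matrix $W(q)$ conjugating the $\varsigma^p$-substituted pair to the normal form at $f(q)$. Hence there are matrices $\Gamma_k(x)$ with
$$M_k^\tau=\Gamma_kB^\tau(q_k)\Gamma_k^{-1},\qquad\Gamma_{k+1}=\Gamma_kW(q_k),\qquad\varepsilon_k:=\det\Gamma_k=\pm1,$$
where $\Gamma_0$ is Lipschitz in $E$.

For a site $n$, let $\Phi_k(n)$ be the transfer matrix from the first site of its $k$-block to $n$, multiplied on the right by $\Gamma_k$. Then
$$\Phi_{k+1}(n)=\Phi_k(n)R_k^n,\qquad\det R_k^n=\pm1.\tag{6.1}$$
Here $R_k^n$ is a product of boundedly many $B^\tau(q_k)$, followed by $W(q_k)$. Which product occurs depends on $\omega,n,k$, but not on $x$. Put $R^n_{i,j}=R_i^n\cdots R_{j-1}^n$.

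At a fixed level $k$, write
$$u_n=\Phi_k(n)^Te_1,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\mathbf c(n)=\Phi_k(n)^{-1}\binom{\psi(n)}{\psi(n-1)}.$$
Then $\psi(n)=u_n^T\mathbf c(n)$. By variation of constants, $(H-E)\psi=g$ is equivalent to
$$\mathbf c(n+1)=D_n\big[\mathbf c(n)-\varepsilon_kJu_ng(n)\big].\tag{6.2}$$
Here $D_n=B^\tau(q_k)$ at the last site of a block of type $\tau$, and $D_n=1$ at all other sites.

Put $E_\zeta=E+\varepsilon_k\zeta/\lambda_k$ and $h_n=u_nu_n^T/\lambda_k$. By (6.2), solutions at energy $E_\zeta$ propagate inside a block $\mathcal I$ by
$$Y(n)=\prod_{l\in\mathcal I,\ l<n}(1-\zeta Jh_l),\tag{6.3}$$
with later factors on the left. Every factor has determinant one. Let $Y_{\mathcal I}$ be the product over the whole block. The transfer matrix of the block at energy $E_\zeta$ is $\Gamma_kB^\tau Y_{\mathcal I}\Gamma_k^{-1}$.

Finally, let $Q_k^\tau=\sum_{n\in\mathcal I}u_nu_n^T$ be the Gram matrix of a block of type $\tau$.

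**Lemma 6.1.** *As quadratic forms, $Q_k^\tau\asymp\lambda_k\,\mathrm{Id}$. The matrices $Q_k^\tau/\lambda_k$ and the unit vectors $\mathbf t_k=\partial_\zeta|_{\zeta=0}f^{k_0+k}\ell(E_\zeta)$ are local.*

*Proof.* Let $\mathbf Q_k=(Q_k^{\mathsf a},Q_k^{\mathsf b})$. By (6.1), $\mathbf Q_{k+1}=\mathcal P_{q_k}\mathbf Q_k$, where the linear map $\mathcal P_q$ sums the forms $R^TQ^\tau R$ over the sub-blocks.

We claim that $\mathcal P_q$ sends every nonzero pair of positive semidefinite forms to a pair of positive definite forms. Both words $\varsigma^p(\tau)$ contain $\mathsf{aaba}$ and $\mathsf{babaab}$. Suppose that $Q^{\mathsf a}\ne0$ and that one image form has a nonzero null vector. Transport that vector to the start of $\mathsf{aaba}$ and call it $\xi$. Then $\xi$, $B^{\mathsf a}\xi$ and $B^{\mathsf b}(B^{\mathsf a})^2\xi$ lie in $\ker Q^{\mathsf a}$, which has dimension at most one. So $\xi$ is a common eigenvector, which is impossible. If $Q^{\mathsf b}\neq0$, the word $\mathsf{babaab}$ similarly gives a common eigenvector of $B^{\mathsf a}B^{\mathsf b}$ and $(B^{\mathsf a})^2B^{\mathsf b}$, which is also impossible.

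The pair $\mathbf Q_0$ is positive definite, since blocks contain two consecutive sites. By compactness, $Q_k^\tau\asymp\|\mathbf Q_k\|\,\mathrm{Id}$. By Birkhoff's theorem [Bi], the maps $\mathcal P_q$ uniformly contract the Hilbert projective metric $d_H$ of this cone. Hence
$$d_H(\mathbf Q_{k+1}(x),\mathbf Q_{k+1}(x'))\le\theta\,d_H(\mathbf Q_k(x),\mathbf Q_k(x'))+C|q_k(x)-q_k(x')|,$$
and so $\mathbf Q_k/\|\mathbf Q_k\|$ is local.

Differentiating (6.3) gives $\lambda_k\mathbf t_k=\mathcal D_{q_k}\mathbf Q_k$. Here $\mathcal D_q$ is linear and Lipschitz in $q$, and its first two components are $-\operatorname{tr}(B^\tau JQ^\tau)$.

By (T1), $|\operatorname{tr}B^\tau|\le2$ for some $\tau$. Let $B_0$ be the traceless part of this matrix. Then $B_0J$ is symmetric with nonnegative determinant, so it is semidefinite. Also $\|B_0\|\ge c$, because the commutator has determinant $-V^2$. Therefore
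$$|\operatorname{tr}(B^\tau JQ_k^\tau)|=|\operatorname{tr}(B_0JQ_k^\tau)|\ge c\|\mathbf Q_k\|.$$
Thus $\lambda_k=|\mathcal D_{q_k}\mathbf Q_k|\asymp\|\mathbf Q_k\|$, and all assertions follow. ∎

For a solution of $H\psi=E\psi$, the vector $\mathbf c$ is constant on each block. The *mass* $\sum|\psi(n)|^2$ of the block is $\asymp\lambda_k|\mathbf c|^2$. Consequently:

$(*)$ *Every solution has comparable masses on adjacent $k$-blocks.*

So a $(k+1)$-block has at least $1+c$ times the mass of any of its sub-blocks. Iterating this and using Lemma 6.1 gives
$$\|R^n_{i,j}\|^2\le C\theta^{j-i}\lambda_j/\lambda_i.\tag{6.4}$$

**Lemma 6.2.** *If $x,x'$ agree on $[i-L,j+L]$, then*
$$\|R^n_{i,j}(x')-R^n_{i,j}(x)\|\le C\theta^L\|R^n_{i,j}(x)\|.$$
*If they agree on $[0,j]$, then $\Phi_j(n;x)^{-1}\Phi_j(n;x')$ is bounded.*

*Proof.* Drop the index $n$, and use primes for $x'$. By (D1) and (D3),
$$\|R_k'-R_k\|\le C\theta^L(\lambda_i/\lambda_k+\lambda_k/\lambda_j).$$
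Choose $l\in[i,j]$ with $\lambda_l^2\asymp\lambda_i\lambda_j$. Up to constants, the first term dominates for $k<l$ and the second for $k\ge l$. We have
$$R'_{i,l}R_{i,l}^{-1}=\prod_{k=i}^{l-1}R_{i,k}(R_k'R_k^{-1})R_{i,k}^{-1}.$$
By (6.4), the $k$-th factor is $1+O(\theta^{L+k-i})$. So the product is $1+O(\theta^L)$. Symmetrically, $R_{l,j}^{-1}R'_{l,j}=1+O(\theta^L)$. This proves the first claim.

For the second claim, only the errors $\lambda_k/\lambda_j$ occur. Apply the symmetric argument to the whole product $\Phi_0R_{0,j}$. ∎

### 6.3. The size of the spectral measures

We need two consequences of (6.2). First, for $n$ in a $k$-block $\mathcal I$,
$$|\mathbf c(n)|\le C\lambda_k^{-1/2}\|\psi\|_{\ell^2(\mathcal I)}+C\lambda_k^{1/2}\|(H-E)\psi\|_{\ell^2(\mathcal I)}.\tag{6.5}$$
Indeed, $\mathbf c$ varies on $\mathcal I$ by at most $C\lambda_k^{1/2}\|g\|$. Lemma 6.1 then gives
$$c\lambda_k^{1/2}|\mathbf c(n)|\le\Big(\sum_{l\in\mathcal I}|u_l^T\mathbf c(n)|^2\Big)^{1/2}\le\|\psi\|+C\lambda_k\|g\|.$$

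Second, $\mathbf c$ can be *steered*. Use a single fundamental matrix of determinant $\varepsilon_k$ on an interval, and let $Q$ be its Gram matrix there. The source $g(l)=\varepsilon_ku_l^TQ^{-1}J\xi$ changes $\mathbf c$ by exactly $\xi$ across the interval. It satisfies
$$\|g\|\le\|Q^{-1}\|^{1/2}|\xi|,\tag{6.6}$$
and all intermediate changes of $\mathbf c$ are $O(\|Q\|^{1/2}\|g\|)$.

Let $\mathbf M_n(S)=\big(\langle\delta_{n-i},1_S(H)\delta_{n-j}\rangle\big)_{i,j=0,1}$ be the matrix spectral measure at $n$.

**Lemma 6.3.** *As quadratic forms, $\mathbf M_n(\Sigma_k(x))\asymp\lambda_k^{-1}\Phi_k(n)\Phi_k(n)^T$.*

*Proof.* Let $P=1_{\Sigma_k(x)}(H)$ and $\mathcal E\psi=\lambda_k^{1/2}\mathbf c(n)$. We must show that $\mathcal EP\mathcal E^*\asymp\mathrm{Id}$. By (D2) and (6.5),
$$|\mathcal EP\psi|\le C\|\psi\|,\qquad|\mathcal E(1-P)\psi|\le C\lambda_k\|(H-E)\psi\|.\tag{6.7}$$
The first inequality is the upper bound.

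For the lower bound, let $\mathcal J_j$ be the interval from $n$ to the end of the $j$-block following the one that contains $n$. It lies in two $j$-blocks, and $\mathcal J_{j+1}$ also contains the next $j$-block. By $(*)$, the mass of any solution on $\mathcal J_{j+1}$ is at least $1+c$ times its mass on $\mathcal J_j$.

Extend $\Phi_k(n)$ to a fundamental matrix on $\mathbb Z$. Given $K$, we can choose $j-k$ depending only on $K$ so that its Gram matrix on $\mathcal J_j$ lies between $K\lambda_k\mathrm{Id}$ and $C_K\lambda_k\mathrm{Id}$. The same holds to the left of $n$.

Given a unit vector $\xi$, steer $\mathbf c$ from $0$ to $\lambda_k^{-1/2}\xi$ on the left of $n$, and back to $0$ on the right. By (6.6), this produces a finitely supported $\psi$ with
$$\mathcal E\psi=\xi,\qquad\|\psi\|\le C_K,\qquad\lambda_k\|(H-E)\psi\|\le CK^{-1/2}.$$
For a large fixed $K$, (6.7) gives $|\mathcal EP\psi-\xi|\le1/2$. Hence $\|P\mathcal E^*\xi\|\ge1/(2C_K)$. ∎

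**Corollary 6.4.** *There are uniformly regular measures $\nu_i^n$ such that, for $x\in X_0$ and $j\ge i$,*
$$\nu_i^n[x_i\ldots x_j]\asymp(\lambda_i/\lambda_j)\|R^n_{i,j}(x)\|^2.$$

*Proof.* For each letter $a$ that occurs at position $i$, fix $x^*\in X_0$ with $x_i^*=a$. For $S\subset[a]$ put
$$\nu_i^n(S)=\lambda_i(x^*)\operatorname{tr}\big[\Phi_i(n;x^*)^{-1}\,\mathbf M_n\big(E(x_0^*\ldots x_{i-1}^*S)\big)\,\Phi_i(n;x^*)^{-T}\big].$$
Give the cylinders of the remaining letters mass zero.

If $x$ agrees with $x^*$ on $[0,i]$, the estimate follows from Lemma 6.3, (6.1) and the second part of Lemma 6.2. For other $x$, change the prefix to that of $x^*$, and use (D1) and Lemma 6.2 with $L=0$. Regularity follows from the estimate, since the matrices $(R_j^n)^{\pm1}$ are bounded. ∎

### 6.4. The Green function

Fix sites $n_1\le n_2$. Since $H$ is real symmetric, this ordering loses no generality.

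**Lemma 6.5.** *There are uniformly bounded $2\times2$ matrices $N_k(x)$, satisfying the condition on $N_k$ in (M3), such that*
$$\langle\delta_{n_1},1_{\Sigma_k(x)}(H)\delta_{n_2}\rangle=\lambda_k^{-1}u_{n_1}^TN_k(x)u_{n_2}.$$

*Proof. Step 1: the contour.* In the variable $\zeta$, the set $\Sigma_k(x)$ becomes a set $Z\subset[-C,C]$. By (D2), its distance from the rest of the rescaled spectrum is at least $4\delta$, for a fixed $\delta>0$. Let $\mathcal C$ be the boundary of
$$\{\zeta:\operatorname{dist}(\operatorname{Re}\zeta,Z)\le2\delta,\ |\operatorname{Im}\zeta|\le2\delta\}.$$
It has bounded length. By Lemma 6.1, $\sum_{l\in\mathcal I}\|h_l\|\le C$. So the matrices (6.3) and their inverses are bounded for bounded $\zeta$.

*Step 2: the renormalized resolvent.* Number the $k$-blocks $\mathcal I_i$, $i\in\mathbb Z$, and let $\tau_i$ be their types. On $\ell^2(\mathbb Z;\mathbb C^2)$ define
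$$(\mathcal L\mathbf c)_i=(B^{\tau_i}Y_{\mathcal I_i})^{-1}\mathbf c_{i+1}-\mathbf c_i.$$
We claim that $\|\mathcal L^{-1}\|\le C$ whenever $\zeta$ is bounded and at distance at least $\delta$ from the rescaled spectrum.

A nonzero element of the kernel would give an $\ell^2$ eigenfunction at $E_\zeta$, so $\mathcal L$ is injective. Let $(\xi_i)\in\ell^2$. On each block, use (6.6) to steer from $0$ to $Y_{\mathcal I_i}\xi_i$ at energy $E$. Call the source $g_0$ and the blockwise solution $\psi_0$. Then $\|g_0\|\le C\lambda_k^{-1/2}\|\xi\|$ and $\|\psi_0\|\le C\lambda_k^{1/2}\|\xi\|$.

The source $g=g_0-(E_\zeta-E)\psi_0$ has the same effect at energy $E_\zeta$, and $\|g\|\le C\lambda_k^{-1/2}\|\xi\|$. Put $\psi=(H-E_\zeta)^{-1}g$. By linearity, its vectors $\mathbf c_i$ at the first sites of the blocks solve $\mathcal L\mathbf c=\xi$. Self-adjointness gives $\|\psi\|\le C\lambda_k\|g\|$, and hence $\|(H-E)\psi\|\le C\|g\|$. Now (6.5) gives $\|\mathbf c\|\le C\|\xi\|$, which proves the claim.

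Let $n_1\in\mathcal I_{i_1}$ and $n_2\in\mathcal I_{i_2}$. For $\psi=(H-E_\zeta)^{-1}\delta_{n_2}$, equation (6.2) and the identity $h_nJu_n=0$ give
$$\mathcal L\mathbf c=-\varepsilon_kY(n_2)^{-1}Ju_{n_2}\,\delta_{i_2},\qquad\psi(n_1)=u_{n_1}^TY(n_1)\mathbf c_{i_1}.$$
Since $dE_\zeta=\varepsilon_k\,d\zeta/\lambda_k$, the Riesz projection formula gives the required identity with
$$N_k(x)=\frac1{2\pi i}\oint_{\mathcal C}Y(n_1)\,(\mathcal L^{-1})_{i_1i_2}\,Y(n_2)^{-1}J\,d\zeta.\tag{6.8}$$
This matrix is bounded.

Now let $x,x'$ agree on $[k-L,k+L]$ with $L\le k$, and use primes for $x'$. We may assume that $L$ is large.

*Step 3: the same contour works for $x'$.* Let $\tilde x\in[x_0\ldots x_k]$. For $i\le k$ put $\zeta_i=\varepsilon_i\lambda_i(E(\tilde x)-E(x))$. At level $i$, the traces are holomorphic in $\zeta$ and uniformly bounded on bounded sets. Hence $q_i(\tilde x)-q_i(x)=\zeta_i\mathbf t_i+O(\zeta_i^2)$. It follows that the point $\zeta_k\in Z$ satisfies
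$$\zeta_k=\varepsilon_i\varepsilon_k\frac{\lambda_k}{\lambda_i}\big\langle q_i(\tilde x)-q_i(x),\mathbf t_i\big\rangle+O(\theta^{k-i}).$$

Fix $k-i$ large. Replace $x$ by $x'$, and $\tilde x$ by $x_0'\ldots x_k'\tilde x_{k+1}\ldots$. The sign $\varepsilon_i\varepsilon_k=\prod_{i\le l<k}\det W(q_l)$ is unchanged for large $L$. By (D1), (D3) and Lemma 6.1, the change in the main term tends to zero uniformly as $L\to\infty$.

So $Z$ and $Z'$ are within Hausdorff distance $\delta$. Therefore $\mathcal C$ encloses exactly the part $Z'$ of the spectrum rescaled at $x'$, and stays at distance at least $\delta$ from that spectrum.

*Step 4: comparing the integrands.* An initial segment of a $k$-block is a disjoint union of boundedly many $i$-blocks for each $i<k$, together with part of a $0$-block. An $i$-block containing a site $n$ contributes
$$\frac{\lambda_i}{\lambda_k}(R_{i,k}^n)^T\,\frac{Q_i^\tau}{\lambda_i}\,R_{i,k}^n$$
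to the sum of the $h_l$ over the segment. By (6.4), this is $O(\theta^{k-i})$. The partial $0$-block contributes $O(\theta^k)$.

The terms with $i<k-L/2$ therefore total $O(\theta^{L/2})$. The other terms change by a relative error $O(\theta^{L/2})$ when $x$ is replaced by $x'$, by (D1) and Lemmas 6.1 and 6.2. After renaming $\theta$, all partial sums of $h_l-h_l'$ within a block are $O(\theta^L)$.

Telescoping gives
$$Y(n)-Y'(n)=-\zeta\sum_{l<n}Y(n)Y(l+1)^{-1}J(h_l-h_l')Y'(l).$$
The factors on either side of $h_l-h_l'$ have bounded variation in $l$. Summation by parts gives $Y(n)-Y'(n)=O(\theta^L)$, and likewise for $Y_{\mathcal I}$. Thus $\|\mathcal L-\mathcal L'\|\le C\theta^L$.

By Steps 2 and 3 and the resolvent identity, the two integrands in (6.8) differ by $O(\theta^L)$ on $\mathcal C$. ∎

### 6.5. Proof of Theorem A

Define a measure on $X_0$ by $\mu(S)=\langle\delta_{n_1},1_{E(S)}(H)\delta_{n_2}\rangle$. Regard $N_k$ as a vector in $\mathbb C^2\otimes\mathbb C^2$, and put
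$$v=\lambda_0^{-1}\,e_1^T\Phi_0(n_1)\otimes e_1^T\Phi_0(n_2),\qquad A_k=\frac{\lambda_k}{\lambda_{k+1}}R_k^{n_1}\otimes R_k^{n_2},\qquad\nu_i=\nu_i^{n_1}+\nu_i^{n_2}.$$
Condition (M1) is Lemma 6.5 combined with (6.1). Condition (M2) follows from Corollary 6.4, because
$$\|A_{i,j}\|\le\frac{\lambda_i}{\lambda_j}\big(\|R_{i,j}^{n_1}\|^2+\|R_{i,j}^{n_2}\|^2\big).$$
Condition (M3) follows from (D1) and Lemmas 6.2 and 6.5, since $v$ is Lipschitz in $E$.

So $\mu$ is a matrix product measure, with constants independent of $\omega,n_1,n_2$. By Proposition 5.2, Theorem 4.1 applies with phase $-\varphi\circ\phi$ and amplitude $\chi\circ E$. Summing over the finitely many pieces of $\Sigma$ gives
$$\sup_{\omega,n_1,n_2}\big|\langle\delta_{n_1},\chi(H)e^{-it\varphi(H)}\delta_{n_2}\rangle\big|\le C(1+|t|)^{-\rho}.$$
The supremum over $n_1,n_2$ is the $\ell^1\to\ell^\infty$ norm. ∎

## References

[An] D. V. Anosov, *Geodesic flows on closed Riemann manifolds with negative curvature*, Proc. Steklov Inst. Math. 90 (1967).

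[BD] J. Bourgain, S. Dyatlov, *Fourier dimension and spectral gaps for hyperbolic surfaces*, Geom. Funct. Anal. 27 (2017).

[BDFY] A. Black, D. Damanik, J. Fillman, G. Young, *Dispersive estimates for limit-periodic Schrödinger operators*, arXiv:2611.31497.

[Bi] G. Birkhoff, *Extensions of Jentzsch's theorem*, Trans. Amer. Math. Soc. 85 (1957).

[Bo] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470 (1975).

[BZ] D. Bambusi, Z. Zhao, *Dispersive estimate for quasi-periodic Schrödinger operators on 1-d lattices*, Adv. Math. 366 (2020).

[Ca] S. Cantat, *Bers and Hénon, Painlevé and Schrödinger*, Duke Math. J. 149 (2009).

[Cs] M. Casdagli, *Symbolic dynamics for the renormalization map of a quasiperiodic Schrödinger equation*, Comm. Math. Phys. 107 (1986).

[DG] D. Damanik, A. Gorodetski, *Hyperbolicity of the trace map for the weakly coupled Fibonacci Hamiltonian*, Nonlinearity 22 (2009).

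[DGY] D. Damanik, A. Gorodetski, W. Yessen, *The Fibonacci Hamiltonian*, Invent. Math. 206 (2016).

[DL] D. Damanik, D. Lenz, *Uniform spectral properties of one-dimensional quasicrystals, I*, Comm. Math. Phys. 207 (1999).

[HP] M. Hirsch, C. Pugh, *Stable manifolds and hyperbolic sets*, Proc. Sympos. Pure Math. 14 (1970).

[JL] S. Jitomirskaya, Y. Last, *Power-law subordinacy and singular spectra I*, Acta Math. 183 (1999).

[L1] G. Leclerc, *Fourier decay of equilibrium states and the Fibonacci Hamiltonian*, arXiv:2507.23731.

[L2] G. Leclerc, *A note on the RAGE Theorem and phase-averaged dispersion for the Fibonacci Hamiltonian*, arXiv:2512.06844.

[L3] G. Leclerc, *Fourier decay of equilibrium states for bunched attractors*, Nonlinearity 37 (2024).

[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge University Press (1993).

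[S1] A. Sütő, *The spectrum of a quasiperiodic Schrödinger operator*, Comm. Math. Phys. 111 (1987).

[S2] A. Sütő, *Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian*, J. Stat. Phys. 56 (1989).

[TZ] M. Tsujii, Z. Zhang, *Smooth mixing Anosov flows in dimension three are exponentially mixing*, Ann. of Math. 197 (2023).
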